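\documentclass[12pt]{amsart}
\usepackage[a4paper, total={156mm, 224mm}, centering]{geometry}
\usepackage{amssymb,mathtools,microtype,hyperref}
\hypersetup{hidelinks}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ber}{\mathsf{P}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\Rat}{\mathrm{Rat}}
\newcommand{\Fix}{\mathrm{Fix}}
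\newcommand{\FL}{\mathrm{FL}}
\newcommand{\hcrit}{h_{\mathrm{crit}}}
\newcommand{\hM}{h_{\sM}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sep}{Sep}
\DeclareMathOperator{\App}{App}

\title[Finite reconstruction from one fixed period]{Finite reconstruction of rational maps from one period independent of the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix any integer $n\geq500$. We prove that, outside the flexible Latt\`es locus, a complex rational map of any degree $d\geq2$ is determined up to finitely many conjugacy classes by the absolute values of the multipliers at the fixed points of its $n$th iterate. Thus McMullen's rigidity theorem for multipliers, and the theorem of Ji and Xie for lengths, hold at a period that does not depend on the degree. We also prove Ingram's lower bound for the critical height in terms of the moduli height with the polynomial constant $d^{-466}$. The main tools are a convex potential of the postcritical measure on the Berkovich line and a finite Liv\v{s}ic theorem with doubly exponential precision.
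\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In this paper $d\geq2$ is an integer, all fields have characteristic zero, and $f^n$ is the $n$th iterate of $f$.

\subsection{Multiplier spectra and the main theorems}
Let $\Rat_d\subseteq\PP^{2d+1}$ be the space of rational maps of degree $d$. Its quotient $\sM_d$ by conjugacy is an affine variety of dimension $2d-2$ over $\Q$; see \cite{Sil98}. A \emph{flexible Latt\`es map} is a map induced on $E/\{\pm1\}$ by $x\mapsto mx+x_0$, where $E$ is an elliptic curve, $m$ is an integer and $2x_0=0$. These maps form a closed subset $\FL_d\subseteq\sM_d$, which is a curve if $d$ is a square and is empty otherwise \cite{Mil06}.

Write $\Fix(f^n)$ for the multiset of the $d^n+1$ fixed points of $f^n$, and $\lambda_n(x)$ for the multiplier of $f^n$ at such a point $x$. The elementary symmetric functions of the $\lambda_n(x)$ give a morphism
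\[
S_n:\sM_d\to\A^{d^n+1}.
\]
Over $\C$, those of the \emph{lengths} $|\lambda_n(x)|$ give a map $L_n:\sM_d(\C)\to\R^{d^n+1}$.

McMullen \cite{McM87} proved that the whole sequence $(S_n)_{n\geq1}$ has finite fibers on $\sM_d\setminus\FL_d$. Ji and Xie \cite[Theorem~1.5]{JX23} proved the same for $(L_n)_{n\geq1}$. By Noetherianity, finitely many $S_n$ suffice in each degree, but this argument does not say how many. Gauthier, Okuyama and Vigny \cite[Theorem~D]{GOV20} showed that the multipliers of one period $n\geq n_1$ suffice. Their $n_1$ depends on $d$, on the masses of the bifurcation current and measure, and on the degree of a projective embedding of $\sM_d$.

Small periods are known to suffice in special families: period one for quadratic maps \cite{Mil93}, periods up to two for polynomials \cite{Hug24}, and periods up to three for cubic maps \cite{Fav25}. They also suffice for \emph{generic} maps of every degree. Gorbovickis \cite{Gor15} proved generic finiteness with periods up to three. Ji and Xie \cite{JX25} proved that the full multiplier spectrum is generically injective, and Zhang \cite{Zha26} recently showed that $(S_1,S_2)$ is already generically injective. These results leave out an unspecified closed subset of $\sM_d$.

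We prove that one period works for all maps of all degrees, even if only lengths are recorded.

\begin{theorem}\label{thm:main}
For all $d\geq2$ and $n\geq500$, the map $L_n$ has finite fibers on $(\sM_d\setminus\FL_d)(\C)$. In particular, the morphism
\[
S_n:\sM_d\setminus\FL_d\to\A^{d^n+1}
\]
is quasi-finite.
\end{theorem}

Theorem~\ref{thm:main} comes from a height inequality. Choose $\mathrm{SL}_2$-invariant forms $Z_0=\Res^N,Z_1,\ldots,Z_M$ over $\Q$, all of degree $2dN$, which embed the GIT compactification $\overline{\sM}_d$ of \cite{Sil98} in $\PP^M$. For $f$ defined over $\overline\Q$, or over the function field of a complex curve, put
\[
\hM(f):=\frac{1}{2dN}\,h\bigl([Z_0(f):\cdots:Z_M(f)]\bigr),\qquad \hcrit(f):=\sum_c\hat h_f(c).
\]
Here $h$ is the Weil height, $\hat h_f$ is the canonical height \cite{CS93}, and $c$ runs over the $2d-2$ critical points with multiplicity. The function $\hM$ is the height for the polarization of $\overline{\sM}_d$ induced by $\mathcal O_{\PP^{2d+1}}(1)$. Over a function field it vanishes exactly when $f$ is isotrivial.

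\begin{theorem}\label{thm:height}
Let $f$ be a rational map of degree $d$ which is not a flexible Latt\`es map.

\textup{(1)} If $f$ is defined over the function field of a complex curve, then
\[
\hcrit(f)\geq2d^{-466}\,\hM(f).
\]

\textup{(2)} If $f$ is defined over $\overline\Q$, then $\hcrit(f)\geq d^{-466}\,\hM(f)-C_d$, where $C_d$ does not depend on $f$.
\end{theorem}

\begin{remark}
An inequality of type (2) was conjectured by Silverman \cite[Conjecture~6.29]{Sil12} and proved by Ingram \cite{Ing18}, using McMullen's theorem. In \cite[Theorem~C]{GOV20} the multiplicative constant is expressed through the mass of the bifurcation measure and the degree of $\sM_d$. The new point in Theorem~\ref{thm:height} is that the constant is a fixed power of $d$. There are about $d^n$ points of period $n$, so a polynomial loss is absorbed by a bounded period. We do not compute $C_d$, and we have not tried to optimize the numbers $466$ and $500$.
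\end{remark}

\begin{remark}
The proof uses neither McMullen's theorem nor Thurston rigidity. It shares its starting point with the proof of McMullen's theorem in \cite{JX23}: degenerate the family, and study a non-archimedean map without repelling cycles. Such a map has potential good reduction or is \emph{affine Bernoulli}, by Luo \cite{Luo22} and by Favre and Rivera-Letelier \cite{FRL25}. Proposition~\ref{prop:annuli} is a quantitative form of this fact. The argument of \cite{JX23} then uses cycles of arbitrarily large period. We use cycles of bounded period and gain the missing precision by choosing the degeneration carefully.
\end{remark}

\subsection{Idea of the proof}
An infinite fiber of $L_n$ gives a map $f$ over a function field whose critical height is very small compared with its total amount of bad reduction. The critical height is the sum of the Lyapunov exponents $\chi$ at all places. So at most places of bad reduction, $\chi$ is much smaller than a number $\ell$ which measures how bad the reduction is.

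Fix such a place. The postcritical measure
\[
\kappa=\sum_{j\geq1}d^{-j}\sum_c\delta_{f^j(c)}
\]
has a convex potential $u$ on the Berkovich line. The mean of $u$ over the preimages of any point $x$ is $u(x)+\chi$. When $\chi$ is small, the preimages of a near minimum of $u$ are again near minima, and convexity forces them to lie close to a segment. It follows that there is an annulus $A$ whose preimages under $f,\ldots,f^4$ are unions of concentric annuli. On each of these, the iterate is close to a monomial $az^b$.

The multiplier of a cycle that stays in these annuli is close to an integer, namely the product of the exponents $b$. Since the multipliers have small height, we can choose the place so that almost all such multipliers of three given periods are \emph{equal} to these integers. A finite Liv\v{s}ic theorem then gives a $1$-form on $A$ which is multiplied by $b$ on each annulus, up to a tiny error. The logarithm of this error is exponential in the period, so a bounded period makes it smaller than $-d^C\ell$ for any prescribed $C$.

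The region between two consecutive annuli is mapped onto a disc. The almost invariant form forces the local degree at a point of this region to depend only on its image, unless some points in a certain finite set are extremely close together. The product formula excludes this at our place. Hence $f$ is a self-covering of an orbifold, and so it is a Latt\`es map. The use of an exactly invariant affine structure to detect such maps is familiar from \cite{Zdu90,EvS11,JX23}.

\subsection{Organization}
Section~\ref{sec:green} compares multipliers with the Lyapunov exponent. Section~\ref{sec:annuli} constructs the annuli. Section~\ref{sec:local} contains the finite Liv\v{s}ic theorem and a criterion, at one place, for a map to be Latt\`es. Theorem~\ref{thm:height}(1) and Theorem~\ref{thm:main} are proved in Section~\ref{sec:global}. Section~\ref{sec:app} deduces Theorem~\ref{thm:height}(2) and lists open questions.

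\section{Green functions and the size of multipliers}\label{sec:green}
In Sections~\ref{sec:green}--\ref{sec:local}, $K$ is a complete algebraically closed non-archimedean field of residue characteristic zero with $|K^\times|=\R_{>0}$, and $f\in K(z)$ has degree $d$. Nonzero integers have absolute value one. The series $\exp$ and $\log$ are inverse isometries between $\{|z|<1\}$ and $\{|z-1|<1\}$. Sums over preimages, fixed points and critical points $c$ are taken with multiplicity.

\subsection{The Berkovich line}
We refer to \cite[Chapters~2 and~9]{BR10} and \cite[\S\S~3--4]{Jon15} for the following facts. Let $\Ber$ be the Berkovich projective line over $K$. Points of $\PP^1(K)$ are called \emph{classical}. The set $\HH$ of points of type~II is a real tree for the hyperbolic metric $\rho$. A \emph{direction} at $x\in\HH$ is a component of $\Ber\setminus\{x\}$.

The map $f$ preserves $\HH$ and its complement, and it is $d$-Lipschitz on $\HH$. If $J\subseteq\HH$ is a compact segment and $f(x)\in J$, then $J$ has a \emph{lift} through $x$. This is a segment $J'\ni x$ which $f$ maps homeomorphically onto $J$, with
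\[
\rho(y,y')\leq\rho(f(y),f(y'))\leq d\,\rho(y,y')\qquad(y,y'\in J').
\]

For $\xi\in\HH$ define
\[
\ell(\xi):=\max_{f(\xi')=\xi}\rho(\xi,\xi'),\qquad \ell_f:=\inf_{\xi\in\HH}\ell(\xi).
\]
The number $\ell_f$ is a conjugacy invariant, and it vanishes if $f$ has good reduction. Lifting segments gives
\begin{equation}\label{eq:ell}
|\ell(x)-\ell(y)|\leq2\rho(x,y),\qquad \rho(\xi,x)\leq\rho(\xi,f(x))+\ell(\xi).
\end{equation}
For $x,y\in\Ber$, let $(x|y)_\xi\in[0,\infty]$ be the length of $[\xi,x]\cap[\xi,y]$.

\subsection{The Green function and the Lyapunov exponent}
Fix $\xi\in\HH$ and a coordinate in which $\xi$ is the Gauss point. Represent a classical point $z$ by a vector $\tilde z\in K^2$ of maximum norm one. Then $(z|z')_\xi=-\log|\tilde z\wedge\tilde z'|$ is minus the logarithm of the chordal distance. Let $\tilde f$ be a homogeneous lift of $f$ whose largest coefficient has absolute value one. Put
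\[
t(x):=\sum_{f(\xi')=\xi}(x|\xi')_\xi,\qquad G:=\sum_{j\geq0}d^{-j-1}\,t\circ f^j,\qquad \res(\xi):=-\log|\Res\tilde f|.
\]
For classical $z$ one has $t(z)=-\log\|\tilde f(\tilde z)\|$, because the continuous extensions of both sides have the same Laplacian and vanish at $\xi$. One coordinate of $\tilde f$ has norm one, and $\res(\xi)$ is the sum of $t$ over its $d$ zeros. Hence
\begin{equation}\label{eq:bounds}
0\leq t\leq d\,\ell(\xi),\qquad 0\leq G\leq2\ell(\xi),\qquad 0\leq\res(\xi)\leq d^2\ell(\xi).
\end{equation}

The Arakelov--Green function of $f$ is
\[
g(x,y):=(x|y)_\xi-G(x)-G(y)+\frac{\res(\xi)}{d(d-1)}.
\]
By \cite[\S~10.2]{BR10}, it does not depend on $\xi$ or on the coordinate, it is continuous in each variable with values in $(-\infty,\infty]$, and
\begin{equation}\label{eq:pull}
\sum_{f(x')=x}g(x',y)=g(x,f(y)).
\end{equation}
From \eqref{eq:bounds} we get, for every $\xi\in\HH$,
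\begin{equation}\label{eq:g}
(x|y)_\xi-4\ell(\xi)\leq g(x,y)\leq(x|y)_\xi+2\ell(\xi).
\end{equation}
In particular $g\geq-4\ell_f$.

Write $\det D\tilde f=\alpha\prod_c(\,\cdot\wedge\tilde c)$, and set
\[
\chi:=\log|\alpha|-\sum_cG(c)+\frac2d\res(\xi).
\]
This is DeMarco's formula \cite{DeM03} for the Lyapunov exponent, which we take as a definition. Let $f^\#$ be the chordal derivative of $f$, extended continuously to $\Ber$.

\begin{lemma}\label{lem:der}
On $\Ber$ we have
\begin{equation}\label{eq:der}
\log f^\#=\log|\alpha|-\sum_c(\,\cdot\,|c)_\xi+2t=\chi-\sum_cg(\,\cdot\,,c)+2G-2G\circ f.
\end{equation}
For $x\in\HH$ we have $\log f^\#(x)=\rho(\xi,x)-\rho(\xi,f(x))$ and
\begin{equation}\label{eq:diag}
g(x,x)-g(f(x),f(x))=\chi-\sum_cg(x,c).
\end{equation}
In particular, $\chi$ is a conjugacy invariant.
\end{lemma}
\begin{proof}
The first equality is $f^\#(z)=|\det D\tilde f(\tilde z)|/\|\tilde f(\tilde z)\|^2$. The second follows from $t=dG-G\circ f$.

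Let $x\in\HH$. After chordal isometries of the source and target, $x$ and $f(x)$ correspond to discs of radii $r$ and $r'$ in the closed unit disc. Rescale both to the unit disc. The reduction of the rescaled map is nonconstant, so its derivative is nonzero. Thus $f^\#(x)=r'/r$, as claimed. Together with \eqref{eq:der} and $(x|x)_\xi=\rho(\xi,x)$, this gives \eqref{eq:diag}.
\end{proof}

\subsection{The multiplier estimate}
We need one result from \cite[Theorem~1.5]{BIJL14}: in residue characteristic zero, every attracting cycle attracts a critical point. Hence
\begin{equation}\label{eq:attr}
\#\{x\in\Fix(f^n)\colon|\lambda_n(x)|<1\}\leq(2d-2)n.
\end{equation}
The next proposition is a variant of \cite[Theorem~A]{GOV20}. We prove it in the form we need.

\begin{proposition}\label{prop:mult}
For every $n\geq1$, we have $\log|\lambda_n(x)|\leq n\ell_f$ for all $x\in\Fix(f^n)$, and
\[
\Bigl|\sum_{x\in\Fix(f^n)}\log^+|\lambda_n(x)|-n(d^n+1)\chi\Bigr|\leq9d^2n^3\ell_f.
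\]
In particular, $\chi\geq0$.
\end{proposition}
\begin{proof}
It suffices to prove both inequalities with $\ell_f$ replaced by a number $l>\ell(\xi)$, for arbitrary $\xi$. The last assertion then follows by letting $n\to\infty$. Put $T=(n+1)l$. For classical $x$, let $x_T$ be the point of $[\xi,x]$ at distance $T$ from $\xi$.

A closed chordal disc of radius $e^{-l}$ contains no preimage of $\xi$. So $t$ is constant on it, and $f$ maps it into one residue class. In isometric coordinates, $f(x+y)=\sum a_iy^i$ with $|a_i|\leq e^{il}$. Therefore $f$ multiplies radii at most $e^{-l}$ by at most $e^l$, and
\[
\log f^\#(x)\leq\log f^\#(x_T)\leq\max\{\log f^\#(x),-(n-1)l\}\leq l.
\]
This gives $\log|\lambda_n(x)|\leq nl$. For $x\in\Fix(f^n)$, put $B(x)=\sum_{j=0}^{n-1}\log f^\#\bigl((f^j(x))_T\bigr)$. Then
\[
\log|\lambda_n(x)|\leq B(x)\leq\log^+|\lambda_n(x)|,
\]
with equalities unless $x$ is attracting. By Lemma~\ref{lem:der}, we always have $\log f^\#(x_T)\geq-d(T+l)$. So \eqref{eq:attr} yields
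\begin{equation}\label{eq:B}
0\leq\sum_{x\in\Fix(f^n)}\bigl(\log^+|\lambda_n(x)|-B(x)\bigr)\leq(2d-2)n^2d(n+2)l\leq6d^2n^3l.
\end{equation}

Since $(x_T|c)_\xi=(x|c_T)_\xi$ and $t(x_T)=t(x)$, formula \eqref{eq:der} gives
\[
\log f^\#(x_T)=\chi-\sum_cg(x,c_T)+2G(x)-2G(f(x))+\sum_c\bigl(G(c)-G(c_T)\bigr).
\]
Put $\Phi=\sum_{x\in\Fix(f^n)}g(x,\cdot\,)$. As $f$ permutes the multiset $\Fix(f^n)$,
\begin{equation}\label{eq:sumB}
\frac1n\sum_{x\in\Fix(f^n)}B(x)=(d^n+1)\chi-\sum_c\Phi(c_T)+(d^n+1)\sum_c\bigl(G(c)-G(c_T)\bigr).
\end{equation}
For $j\leq n$, the points $f^j(c)$ and $f^j(c_T)$ lie in one disc of radius $e^{-l}$, so $t$ takes the same value at them. Hence $|G(c)-G(c_T)|\leq d^{-n}l$.

It remains to bound $\Phi(c_T)$. Factoring the form $\tilde f^n(\tilde z)\wedge\tilde z$ shows that $\Phi(z)=g(z,f^n(z))+\gamma$ for classical $z$, with $\gamma$ constant. Sum this over $z\in f^{-n}(y)$, where $y$ is not periodic. By \eqref{eq:pull} we get $\Phi(y)=g(y,f^n(y))+d^n\gamma$, so $\gamma=0$. By \eqref{eq:g} and continuity, $\Phi\geq-4l$.

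Consider the closed disc of radius $e^{-T}$ about $c$. If $f^n$ maps it into a different residue class, then $(z|f^n(z))_\xi=0$ on it. Otherwise $f^n(z)-z$ is a power series in $z-c$ with linear coefficient $-1$. Then $|f^n(z)-z|\geq e^{-T}$ outside finitely many open subdiscs of radius $e^{-T}$. In both cases $c_T$ is a limit of classical points at which $\Phi\leq T+2l$. Thus $|\Phi(c_T)|\leq(n+3)l$, and \eqref{eq:sumB} gives
\[
\Bigl|\sum_{x\in\Fix(f^n)}B(x)-n(d^n+1)\chi\Bigr|\leq(2d-2)n(n+5)l\leq3d^2n^3l.
\]
Combine this with \eqref{eq:B}.
\end{proof}

\section{Small exponents and annular branches}\label{sec:annuli}
In this section and the next we write $\ell=\ell_f$.

\subsection{The postcritical potential}
For a function $v$ on $\HH$, put $\sL v(x)=d^{-1}\sum_{f(x')=x}v(x')$. Define
\[
\kappa:=\sum_{j\geq1}d^{-j}\sum_c\delta_{f^j(c)},\qquad u(x):=g(x,x)-\int g(x,p)\,d\kappa(p)\quad(x\in\HH).
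\]

\begin{lemma}\label{lem:u}
The measure $\kappa$ has mass $2$, and its atoms have mass at most $1$. The function $u$ is convex along segments, its outgoing slope in a direction $B$ is $1-\kappa(B)$, and
\[
\sL u=u+\chi.
\]
\end{lemma}
\begin{proof}
The total mass is $(2d-2)/(d-1)=2$. The sum of the terms with $j\leq k$ is $d^{-k}$ times the branch divisor of $f^k$, whose coefficients are less than $d^k$. This bounds the atoms.

Because $\kappa$ has mass $2$, the terms $G(x)$ cancel, and up to a constant
\[
u(x)=\frac12\int\bigl(\rho(\xi,x)-2(x|p)_\xi\bigr)\,d\kappa(p).
\]
The integrand is convex in $x$, with slope $-1$ towards $p$ and $+1$ in all other directions. This gives the convexity and the slopes.

Put $v_1(x)=g(x,x)$, $v_2=\int g(\,\cdot\,,p)\,d\kappa(p)$ and $v_3=d^{-1}\sum_cg(\,\cdot\,,f(c))$. By \eqref{eq:diag} and \eqref{eq:pull}, $\sL v_1=v_1+\chi-v_3$. By \eqref{eq:pull}, $\sL v_2=v_2-v_3$. Subtract.
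\end{proof}

\subsection{Backward orbits near a segment}
The function $u$ need not have a minimum, so we add a small multiple of a distance function.

\begin{lemma}\label{lem:segment}
Suppose that $\ell>0$ and $\chi\leq\delta\ell$, where $0<\delta<1$. There is $x_0\in\HH$ with $\ell(x_0)\leq2d\ell$ and the following property. For each $j$, the convex hull $\sT_j$ of $\bigcup_{0\leq i\leq j}f^{-i}(x_0)$ lies within distance $18d^j\delta\ell$ of a segment.
\end{lemma}
\begin{proof}
Choose $\xi$ with $(2d-1)\ell(\xi)\leq2d\ell$. For $x\in\HH$, let $D_x$ be the set of classical $p$ with $x\in[\xi,p]$. Let $\Sigma$ be the set of $x$ with $\kappa(D_x)\geq1+\delta$. It contains $\xi$. Any two of the sets $D_x$ with $x\in\Sigma$ meet, so $\Sigma$ is an arc starting at $\xi$.

Take a finite set of $\kappa$-mass greater than $2-\delta$. By the bound on atoms, each $D_x$ with $x\in\Sigma$ contains two points of this set. So $\Sigma$ lies in a compact finite subtree of $\HH$. By continuity of $\kappa$ from above, $\Sigma=[\xi,x_0]$ for some $x_0\in\HH$.

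A direction at $x_0$ not containing $\xi$ has mass at most $1+\delta$, so the slope of $u$ there is at least $-\delta$. If $x_0\neq\xi$, the direction containing $\xi$ has mass at most $1-\delta$, so the slope there is at least $\delta$.

Let $f(x')=x_0$. If $x'$ lies in the direction of $\xi$, then $u(x')-u(x_0)\geq\delta\rho(x_0,x')$. Otherwise \eqref{eq:ell} gives $\rho(x_0,x')\leq\ell(\xi)$, and so $u(x')-u(x_0)\geq-\delta\ell(\xi)$. These $d$ differences add up to $d\chi\leq d\delta\ell(\xi)$. It follows that $\ell(x_0)\leq(2d-1)\ell(\xi)\leq2d\ell$.

The convex function $U=u+\delta\rho(\xi,\cdot\,)$ has nonnegative slopes at $x_0$. After subtracting a constant, $U\geq U(x_0)=0$. By Lemma~\ref{lem:u} and \eqref{eq:ell},
\[
\sL U\leq U+\chi+\delta\ell(\xi)\leq U+3\delta\ell.
\]
As $U\geq0$, this gives $U(x)\leq d\,(U(f(x))+3\delta\ell)$ for all $x$. By induction and convexity, $0\leq U\leq6d^j\delta\ell$ on $\sT_j$.

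At any point, the slopes of $U$ in three distinct directions add up to at least $3-2=1$. One of them is at least $1/3$. So every tripod in $\sT_j$ has a leg of length at most $18d^j\delta\ell$. Take a longest segment in $\sT_j$. A point of $\sT_j$ at distance $r>0$ from it spans with it a tripod whose three legs have length at least $r$. Hence $r\leq18d^j\delta\ell$.
\end{proof}

\subsection{Annular branches}
Given a coordinate $z$, we identify $r\in\R$ with the point of $\HH$ defined by the disc $\{|z|\leq e^r\}$. Thus $\R$ is the \emph{axis} joining $0$ to $\infty$. For an interval $J$, let $|J|$ be its length and let $A(J)=\{\log|z|\in J\}\subseteq\Ber$. For an analytic function $E=\sum a_iz^i$ on $A(J)$, put
\[
|E|_r=\max_i|a_i|e^{ir},\qquad\|E\|_J=\sup_{r\in J}|E|_r.
\]
If $E$ has no zero, then $E=az^b(1+w)$ with $|w|_r<1$ for all $r\in J$. For $J=[r_1,r_2]$, write $J^{(\tau)}=[r_1+\tau,r_2-\tau]$.

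\begin{proposition}\label{prop:annuli}
Suppose that $\ell>0$ and $\chi\leq d^{-30}\ell$. There are a coordinate $z$ and a compact interval $I$, with $|I|\leq d^6\ell$ and $\ell(r)\leq d^6\ell$ for all $r\in I$, such that the following hold for $1\leq k\leq4$.

\textup{(1)} The set $f^{-k}(A(I))$ is a disjoint union of at least $2^k$ annuli $A(J)$. On each of them,
\[
f^k=a_Jz^{b_J}(1+w_J),\qquad1\leq|b_J|\leq d^k,\qquad\|w_J\|_J<1,
\]
and $r\mapsto b_Jr+\log|a_J|$ maps $J$ onto $I$.

We call these intervals $J$ the \emph{branches} of $f^k$. All but the leftmost and the rightmost are called \emph{inner}.

\textup{(2)} Every inner branch of $f^k$ lies in $I^\circ:=I^{(d^{-6}\ell)}$.

\textup{(3)} Some inner branch $J$ of $f^2$ satisfies $b_J^2\geq d$.

\textup{(4)} The inner branches of $f^3$ lie in the convex hull of those of $f^4$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:segment} with $\delta=d^{-30}$. Put $\eta=d^{-16}\ell$ and $\sigma=d^{-12}\ell$. Choose $z$ so that every point of $\sT_9$ is at distance less than $\eta$ from the axis. Lifting segments shows that $f^{-1}(\sT_j)\subseteq\sT_{j+1}$.

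Let $H_j=\sT_j\cap\R$. Since $\sT_1$ contains a segment of length $\ell(x_0)\geq\ell$, we have $|H_1|\geq\ell-2\eta$. Put
\[
I':=H_1^{(2\sigma)}\ \subseteq\ I:=H_5^{(2\sigma)}\ \subseteq\ I^+:=H_5^{(\sigma)}.
\]
Then $|I'|\geq\ell/2$, and every point of $\sT_5$ is within $3\sigma$ of $I$. By \eqref{eq:ell}, $\sT_5$ lies within $10d\ell$ of $x_0$. So $|I|\leq20d\ell$ and $\ell(r)\leq22d\ell$ on $I$, and both bounds are at most $d^6\ell$.

\smallskip
\emph{The branches.} Let $F=f^k$ with $1\leq k\leq4$, and suppose that $F(y)\in I^+$. A lift of $H_5$ through $y$ lies in $\sT_9$, and both of its ends are at distance at least $\sigma/d^4=\eta$ from $y$. If $y$ were off the axis, one half of the lift would lead away from the axis, and its end would be too far from it. Hence $F^{-1}(I^+)\subseteq\R$.

Let $J^+$ be the interior of a lift of $I^+$. Let $r\in J^+$, and let $B$ be a direction at $r$ disjoint from the axis. The set $F(B)$ is connected and disjoint from $I^+$, and its closure contains the interior point $F(r)$ of $I^+$. So it contains neither $0$ nor $\infty$. Thus $F=az^b(1+w)$ on $A(J^+)$, and $F$ acts on $J^+$ by $r\mapsto br+\log|a|$, with $b\neq0$.

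Two such open intervals $J^+$ that meet carry the same affine map, so they coincide. Let $J\subseteq J^+$ be the part lying over $I$. The map $F:A(J)\to A(I)$ has degree $|b|$, and each point of $J$ has multiplicity $|b|$. Counting the preimages of a point of $I$ gives $\sum_J|b_J|=d^k$. So the annuli $A(J)$ exhaust $F^{-1}(A(I))$. This proves (1), apart from the number of branches.

Each branch contains a lift of $I'$. This lift lies in $H_5$ and has length at least $\ell/(2d^4)\geq d^{-6}\ell+2\sigma$. An inner branch lies between two such lifts, which proves (2).

\smallskip
\emph{The number of branches.} Suppose that $f$ has only one branch. Then each $y\in I$ has a single preimage $\gamma(y)$, where $\gamma:\R\to\R$ is affine of slope $\pm1/d$, and $\ell(y)=|y-\gamma(y)|$. Choose $x_1,x_2,x_3$ with $f(x_{j+1})=x_j$, and choose $y_j\in I$ within $3\sigma$ of $x_j$. Lifting $[x_j,y_j]$ gives $|y_{j+1}-\gamma(y_j)|\leq6\sigma$. Hence
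\[
\ell(y_0)\leq2d\ell+6\sigma,\qquad\ell(y_{j+1})\leq\ell(y_j)/d+12\sigma.
\]
It follows that $\ell(y_3)\leq\ell/2+24\sigma<\ell$, contrary to the definition of $\ell$.

So $f$ has $p\geq2$ branches. Let $d_1,\ldots,d_p$ be their degrees $|b_J|$, and let $y_*$ be the midpoint of $I'$. For $k\leq4$, each point of $f^{-k}(y_*)$ is the midpoint of a lift of $I'$, so it lies in $I$. Counting these preimages with their multiplicities shows that $f^k$ has $p^k$ branches, of degrees $d_{i_1}\cdots d_{i_k}$. This completes (1).

Each branch of $f^3$ contains $p\geq2$ points of $f^{-4}(y_*)$, and these lie in distinct branches of $f^4$. Applying this to the leftmost and rightmost branches of $f^3$ gives (4).

Finally, delete any two entries of the matrix $(d_id_j)$. The remaining entries add up to at least $d$. Indeed, either a full row or column survives, or $p=2$ and the remaining sum is $2d_1d_2$ or $d_1^2+d_2^2$. So $\sum|b_J|\geq d$, the sum being over the inner branches of $f^2$. These branches are disjoint subintervals of $I$ of lengths $|I|/|b_J|$, so $\sum1/|b_J|\leq1$. Therefore $\max b_J^2\geq d$, which is (3).
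\end{proof}

\section{A local criterion for Latt\`es maps}\label{sec:local}
\subsection{Estimates on annuli}
\begin{lemma}\label{lem:convex}
Let $E=\sum a_iz^i$ be analytic on $A(J)$, where $J$ is compact and $\|E\|_J\leq1$. Let $\tau>0$ and $r\in J^{(\tau)}$.

\textup{(1)} If $|E|_r=|a_i|e^{ir}$, then $\log|E|_r\leq-|i|\tau$.

\textup{(2)} For every $r_0\in J$, we have $\log|E|_r\leq(\tau/|J|)\log|E|_{r_0}$.
\end{lemma}
\begin{proof}
Part (1) follows from $|a_i|e^{i(r\pm\tau)}\leq1$. For (2), the function $\log|E|_r$ is convex and nonpositive, and $r$ lies between $r_0$ and an endpoint of $J$.
\end{proof}

Let $0<\varepsilon<1$. An analytic function on a circle $\{\log|z|=r\}$ is \emph{$\varepsilon$-constant} if it equals $a(1+w)$ with $a\in K^\times$ and $|w|_r\leq\varepsilon$. Such functions form a group under multiplication.

\begin{lemma}\label{lem:residue}
Let $V$ be the annulus $A([r_1,r_2])$ or the disc $\{\log|z|\leq r_2\}$. Let $\Theta$ be meromorphic on $V$ and $\varepsilon$-constant on each boundary circle. Let $Z$ be its set of zeros and poles. Then every $x\in Z$ satisfies
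\[
\sum_{y\in Z\setminus\{x\}}(x|y)_{r_2}\geq\log(1/\varepsilon).
\]
\end{lemma}
\begin{proof}
Rescale so that $r_2=0$, and put $Q=\prod_{y\in Z\setminus\{x\}}(z-y)$. On each boundary circle, $|Q|\leq1$ and $|z\Theta'/\Theta|\leq\varepsilon$. So the constant Laurent coefficient of $zQ\Theta'/\Theta$ on that circle has absolute value at most $\varepsilon$. On the other hand,
\[
Q\,\frac{\Theta'}{\Theta}-\frac{\ord_x(\Theta)\,Q(x)}{z-x}
\]
is analytic on $V$. Hence the outer coefficient minus the inner one, or the outer one alone for a disc, equals $\ord_x(\Theta)Q(x)$. Thus $|Q(x)|\leq\varepsilon$, which is the assertion.
\end{proof}

\subsection{A finite Liv\v{s}ic theorem}
Liv\v{s}ic's theorem \cite{Liv72} says that a H\"older function on a hyperbolic system whose sums over all cycles vanish is a coboundary. For a version with finitely many closed orbits of an Anosov flow, see \cite{GL21}. Combined with Lemma~\ref{lem:convex}(1), the next statement gives an error that is doubly exponentially small in the period. It also allows many exceptional cycles.

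\begin{proposition}\label{prop:livsic}
Let $b$ be an integer with $|b|\geq2$, and let $J$ be a compact interval contained in the interior of $I=bJ$. Let $F=z^b(1+w)$ with $\|w\|_J<1$, and let $\varphi$ be analytic on $A(J)$. Let $m\geq2$ be even, and let $R$ be an integer with $1\leq R<|b|^{m/2}$. Suppose that $\sum_{j=0}^{m-1}\varphi(F^j(x))$ is nonzero for fewer than
\[
\frac{b^m-1}{2mR}
\]
fixed points $x$ of $F^m$ on the circle $\{|z|=1\}$.

Then there is an analytic function $\psi$ on $A(I)$, with $\|\psi\|_I\leq\|\varphi\|_J$, such that
\[
E=\varphi+\psi\circ F-\psi=\sum a_iz^i
\]
satisfies $|E|_0=|a_i|$ for some $i$ with $|i|\geq R$.
\end{proposition}
\begin{proof}
Note that $0\in J$. Let $\mathcal B$ be the Banach space of analytic functions on $A(I)$ with zero constant term. The operator
\[
\Pi\Bigl(\sum c_iz^i\Bigr)=\sum_{i\neq0}c_{bi}z^i
\]
sends analytic functions on $A(J)$ to $\mathcal B$, and has norm at most one. For $\psi\in\mathcal B$ we have
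\[
\Pi(\psi\circ F-\psi)=\psi+\Pi\bigl(\psi\circ F-\psi(z^b)\bigr)-\Pi\psi.
\]
Expanding in monomials gives $\|\psi\circ F-\psi(z^b)\|_J\leq\|w\|_J\|\psi\|_I$. Also $\|\psi\|_J\leq e^{-\tau}\|\psi\|_I$ if $J\subseteq I^{(\tau)}$, because $\psi$ has no constant term. So $\psi\mapsto\Pi(\psi\circ F-\psi)$ differs from the identity by an operator of norm less than one. It is therefore an isometric automorphism of $\mathcal B$. We choose $\psi$ with $\Pi E=0$. Then $\|\psi\|_I\leq\|\varphi\|_J$, and no nonzero exponent occurring in $E$ is divisible by $b$.

Suppose that the conclusion fails; in particular $E\neq0$. Divide $E$ by a constant of absolute value $|E|_0$ and reduce. We obtain a nonzero Laurent polynomial $W$ over the residue field, all of whose exponents satisfy $|i|<R$.

On the unit circle, $F$ reduces to $z^b$. Let $\mu$ be the group of $(b^m-1)$th roots of unity in the residue field. By Hensel's lemma, each $\zeta\in\mu$ is the reduction of a fixed point of $F^m$. The sums of $E$ and $\varphi$ along its orbit agree. So the function
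\[
\widehat W(\zeta)=\sum_{j=0}^{m-1}W(\zeta^{b^j})
\]
is nonzero at fewer than $(b^m-1)/(2mR)$ elements of $\mu$.

We claim that the numbers $ib^j$, where $0\leq j<m$ and $i$ is a nonzero exponent of $W$, are distinct modulo $b^m-1$. Since $b^m\equiv1$, a coincidence can be written, after exchanging its two sides if necessary, as $ib^j\equiv i'$ with $0\leq j\leq m/2$. But
\[
|ib^j-i'|\leq(R-1)(|b|^{m/2}+1)<b^m-1.
\]
So $ib^j=i'$. As $b\nmid i'$, this forces $j=0$ and $i=i'$, proving the claim. These numbers are also nonzero modulo $b^m-1$, and the constant term of $W$ is multiplied by the unit $m$.

Thus $\widehat W$ is a nontrivial linear combination of at most $2mR$ distinct characters of $\mu$. By the Vandermonde determinant, it cannot vanish at $2mR$ consecutive powers of a generator. So it is nonzero at no fewer than $(b^m-1)/(2mR)$ elements of $\mu$, a contradiction. (This last step is the uncertainty principle of \cite{DS89}.)
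\end{proof}

\subsection{The criterion}
Let $P$ be the set of critical values of $f^4$; it contains those of $f^3$. Put
\begin{gather*}
X:=P\cup f^{-3}(P)\cup f^{-4}(P),\qquad\sN:=\{480,483,484\},\\
\sQ:=\{a^{240}b\colon a,b\in\mathbb Z,\ 2\leq a\leq d^2,\ 1\leq|b|\leq d^4\}.
\end{gather*}
Then $\#X\leq8(d-1)(1+d^3+d^4)\leq d^8$ and $\#\sQ\leq d^7$. Define
\[
\Sep:=\sum_{\substack{x,y\in X\\x\neq y}}\bigl(g(x,y)+4\ell\bigr),\qquad
\App:=\sum_{n\in\sN}\sum_{q\in\sQ}\ \sum_{\substack{x\in\Fix(f^n)\\\lambda_n(x)\neq q}}\log^+\frac1{|\lambda_n(x)-q|}.
\]
All terms are nonnegative. The first sum is large when two points of $X$ are close. The second is large when many multipliers are close to an integer in $\sQ$ without being equal to it.

We use the following classical facts; see \cite[\S\S~3--5]{Mil06} and \cite[\S~9]{DH93}. Suppose that there is a function $\nu:\PP^1\to\mathbb Z_{\geq1}$, equal to $1$ outside a finite set, such that
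\begin{equation}\label{eq:orbifold}
\nu(f(y))=\nu(y)\deg_yf\qquad\text{for all }y.
\end{equation}
Then $f$ is a Latt\`es map. A Latt\`es map that is not flexible comes from an elliptic curve with complex multiplication, and is conjugate to a map defined over $\overline\Q$. These facts pass from $\C$ to $K$ by the Lefschetz principle.

\begin{theorem}\label{thm:local}
Suppose that $\ell>0$ and
\[
\chi\leq d^{-30}\ell,\qquad\Sep\leq d^{21}\ell,\qquad\App\leq d^{44}\ell.
\]
Then $f$ is a flexible Latt\`es map.
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:annuli}. Let $J_0$ be an inner branch of $F_0=f^2$ whose exponent $b$ satisfies $b^2\geq d$. Multiplying $z$ by a constant, which translates the axis, we may assume that $F_0=z^b(1+w)$ on $A(J_0)$. Then $I=bJ_0$ and $0\in J_0\subseteq I^\circ$.

Let $J$ be an inner branch of $F=f^k$, where $2\leq k\leq4$, and let $J^\circ$ be the part of $J$ lying over $I^\circ$. By Proposition~\ref{prop:annuli},
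\begin{equation}\label{eq:margin}
J^\circ=J^{(\tau)}\quad\text{with}\quad\tau\geq d^{-6-k}\ell\quad\text{and}\quad\tau/|J|\geq d^{-12}.
\end{equation}
The function $zF'/(b_JF)-1=b_J^{-1}z\,(\log(1+w_J))'$ has norm less than one on $A(J)$ and has no constant term. In particular $F$ is unramified over $A(I)$. Put
\[
\varphi_J:=\log\frac{zF'}{b_JF}.
\]
Then $\|\varphi_J\|_J<1$, and Lemma~\ref{lem:convex}(1) gives $\log|\varphi_J|_r\leq-d^{-10}\ell$ for $r\in J^\circ$.

\smallskip
\emph{Step 1: most multipliers are integers.} Fix a sequence $J_1,\ldots,J_p$, where $J_i$ is an inner branch of $f^{k_i}$. Assume that $n=\sum k_i\in\sN$ and $q=\prod b_{J_i}\in\sQ$. Consider classical points $x_i\in A(J_i)$ with $f^{k_i}(x_i)=x_{i+1}$, the indices being taken modulo $p$. Since inner branches lie in $I^\circ$, we have $x_i\in A(J_i^\circ)$. By the chain rule,
\[
\lambda_n(x_1)=q\exp\Bigl(\sum_i\varphi_{J_i}(x_i)\Bigr).
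\]
Call $x_1$ \emph{exact} if the sum vanishes. A point that is not exact contributes at least $d^{-10}\ell$ to $\App$. So, for each such sequence of branches, at most $d^{54}$ points $x_1$ are not exact.

\smallskip
\emph{Step 2: an almost invariant form.} Put $m=240$ and $R=d^{55}$. Since $b^m\geq d^{120}$ and $2m\leq d^9$, we have
\[
R<|b|^{m/2}\qquad\text{and}\qquad\frac{b^m-1}{2mR}\geq d^{55}.
\]
By Step~1, with $J_0$ repeated $m$ times, Proposition~\ref{prop:livsic} applies to $F_0$ and $\varphi_{J_0}$. Let $\psi$ be the function it provides, so that $\|\psi\|_I<1$. Put
\[
\omega:=\exp(\psi)\,\frac{dz}z,\qquad E_J:=\varphi_J+\psi\circ F-\psi
\]
for each inner branch $J$ of $F=f^k$. The form $\omega$ has no zero on $A(I)$, we have $\|E_J\|_J<1$, and
\begin{equation}\label{eq:omega}
F^*\omega=b_J\exp(E_J)\,\omega\qquad\text{on }A(J).
\end{equation}
As $0\in J_0^\circ$, Lemma~\ref{lem:convex} and \eqref{eq:margin} give
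\begin{equation}\label{eq:E0}
\log|E_{J_0}|_0\leq-d^{47}\ell,\qquad\log|E_{J_0}|_r\leq-d^{35}\ell\quad(r\in J_0^\circ).
\end{equation}

Now let $J$ be an inner branch of $F=f^k$ with $k\in\{3,4\}$. Consider the sequence consisting of $J$ followed by $m$ copies of $J_0$. The inverses of the corresponding affine maps compose to a contraction of $I$ into $J$, with a fixed point $r'\in J^\circ$. The map $F_0^m\circ F$ preserves the circle $\{\log|z|=r'\}$, where it reduces to a monomial of exponent $q=b^mb_J$. By Hensel's lemma it has $|q-1|\geq d^{120}-1$ fixed points there, in distinct residue classes. By Step~1, at least $2R$ of them are exact. At an exact point $x$ the terms involving $\psi$ telescope, so
\[
E_J(x)=-\sum_{j=0}^{m-1}E_{J_0}\bigl(F_0^j(F(x))\bigr).
\]
Hence $\log|E_J(x)|\leq-d^{35}\ell$ by \eqref{eq:E0}.

Suppose that $\log|E_J|_{r'}>-d^{35}\ell$. Then the normalized reduction of $E_J$ on this circle is a nonzero Laurent polynomial with at least $2R$ nonzero roots. So it has an exponent $i$ with $|i|\geq R$. Lemma~\ref{lem:convex}(1) gives $\log|E_J|_{r'}\leq-d^{45}\ell$, a contradiction. Thus $\log|E_J|_{r'}\leq-d^{35}\ell$, and Lemma~\ref{lem:convex}(2) gives
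\begin{equation}\label{eq:EJ}
|E_J|_r\leq\varepsilon:=\exp(-d^{23}\ell)\qquad(r\in J^\circ).
\end{equation}

\smallskip
\emph{Step 3: separation.} For $r\in I$ and $x\in X$, the bound \eqref{eq:g} gives
\[
\sum_{y\in X\setminus\{x\}}(x|y)_r\leq\Sep+4\ell(r)\,\#X\leq d^{21}\ell+4d^{14}\ell<\log(1/\varepsilon).
\]
Let $\Delta_+=\{|z|\leq1\}$ and $\Delta_-=\{|1/z|\leq1\}$, and let $C=\{|z|=1\}$. Lemma~\ref{lem:residue} now gives the following statement.

\begin{itemize}
\item[$(*)$] Let $V$ be $\Delta_+$, $\Delta_-$, or an annulus $A([r_1,r_2])\subseteq A(I)$. If a meromorphic function on $V$ is $\varepsilon$-constant on each boundary circle and has all its zeros and poles in $X$, then it has no zeros or poles.
\end{itemize}

\smallskip
\emph{Step 4: local degrees.} Let $F=f^k$ with $k\in\{3,4\}$. For a branch $J$ of $F$, let $r_J\in J$ be the point over $0$, and let $C_J$ be the circle $\{\log|z|=r_J\}$. These circles make up $F^{-1}(C)$. If $J<J'$ are consecutive inner branches, we call
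\[
V=A([r_J,r_{J'}])\subseteq A(I)
\]
a \emph{fold} of $F$. The function $\log|F|$ does not vanish between $C_J$ and $C_{J'}$, and it changes sign across each of these circles. So $V$ is a component of $F^{-1}(\Delta)$, where $\Delta$ is $\Delta_+$ or $\Delta_-$, and adjacent folds map to different discs. The map $F:V\to\Delta$ is finite and surjective, of degree $M=|b_J|+|b_{J'}|$.

Let $\zeta=z^{\pm1}$ be the coordinate on $\Delta$. Define
\[
\beta:=\frac{d\zeta}{\omega}\ \text{ on }C,\qquad\Psi:=\frac{d(\zeta\circ F)}{\omega}\ \text{ on }V,\qquad N(y):=\prod_{\substack{x\in V\\F(x)=y}}\Psi(x)\ \text{ on }\Delta,
\]
where the product is taken with multiplicity. The function $\Psi$ is analytic, with $\ord_x\Psi=\deg_xF-1$. Its norm $N$ is analytic, with all its zeros in $P$.

By \eqref{eq:omega} and \eqref{eq:EJ}, the function $\Psi/(\beta\circ F)=F^*\omega/\omega$ is $\varepsilon$-constant on $C_J$ and on $C_{J'}$. Every point of $C$ has $|b_J|$ preimages in $C_J$ and $|b_{J'}|$ in $C_{J'}$. So $N/\beta^M$ is $\varepsilon$-constant on $C$. It follows that $\Psi^M/(N\circ F)$ is $\varepsilon$-constant on both boundary circles of $V$. Its zeros and poles lie in $F^{-1}(P)\subseteq X$, so by $(*)$ it has none. Comparing orders gives
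\begin{equation}\label{eq:localdeg}
1-\frac1{\deg_xF}=\frac{\ord_{F(x)}N}{M}\qquad\text{for all classical }x\in V.
\end{equation}

Let $V_1$ be any other fold of $f^3$ or of $f^4$ that maps to $\Delta$, with degree $M_1$ and norm $N_1$. Then $N^{M_1}/N_1^M$ is $\varepsilon$-constant on $C$, and its zeros and poles lie in $P$. By $(*)$, we have $\ord_yN/M=\ord_yN_1/M_1$ for all classical $y\in\Delta$.

Thus the local degree in \eqref{eq:localdeg} depends only on the point $F(x)$, and not on the fold or on $k$. There is no conflict on $C=\Delta_+\cap\Delta_-$, because $F$ is unramified over $A(I)$. Both discs occur, since $f^3$ has at least six inner branches. We obtain a function $\nu:\PP^1(K)\to\mathbb Z_{\geq1}$, equal to $1$ outside $P$ and on $A(I)$, such that
\begin{equation}\label{eq:nu}
\deg_xf^k=\nu(f^k(x))
\end{equation}
for $k\in\{3,4\}$ and $x$ in any fold of $f^k$. This equality also holds on $A(J)$ for every branch $J$ of $f^k$, where both sides are $1$. So it holds whenever $\log|x|$ lies in the convex hull of the inner branches of $f^k$.

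\smallskip
\emph{Step 5: conclusion.} Let $y\in\PP^1(K)$, and choose $x$ in a fold of $f^3$ with $f^3(x)=y$. By Proposition~\ref{prop:annuli}(4), equality \eqref{eq:nu} holds at $x$ for both $k=3$ and $k=4$. Therefore
\[
\nu(f(y))=\deg_xf^4=\deg_xf^3\cdot\deg_yf=\nu(y)\deg_yf.
\]
This is \eqref{eq:orbifold}, so $f$ is a Latt\`es map. The absolute value is trivial on $\overline\Q$, so every map defined over $\overline\Q$ has good reduction. Since $\ell>0$, the Latt\`es map $f$ is flexible.
\end{proof}

\section{Rigidity}\label{sec:global}
\subsection{The choice of a place}
Let $f$ be a rational map of degree $d$ over the function field of a smooth projective complex curve $B$. For $v\in B$, put $|a|_v=e^{-\ord_va}$. Embed the completion at $v$ in a field $K_v$ as in Section~\ref{sec:green}, for instance the field of complex Hahn series with real exponents. Write $\ell_v$, $\chi_v$, $g_v$, $\Sep_v$ and $\App_v$ for the quantities attached to $f$ over $K_v$. We have $\ell_v=0$ for all but finitely many $v$. Put
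\[
\Lambda:=\sum_v\ell_v.
\]
Replacing $B$ by a finite cover multiplies $\Lambda$ and all heights by the degree of the cover. We may thus assume that any given finite set of algebraic points is defined over $\C(B)$.

Take any lift $\tilde f$ over $\C(B)$, and choose vectors $\tilde c$ with $\det D\tilde f=\prod_c(\,\cdot\wedge\tilde c)$. Put $\mathcal G_v=\lim_jd^{-j}\log\|\tilde f^j\|_v$. For arbitrary lifts $\tilde x,\tilde y$, the definitions of Section~\ref{sec:green} read
\begin{align*}
g_v(x,y)&=-\log|\tilde x\wedge\tilde y|_v+\mathcal G_v(\tilde x)+\mathcal G_v(\tilde y)-\frac{\log|\Res\tilde f|_v}{d(d-1)},\\
\chi_v&=\sum_c\mathcal G_v(\tilde c)-\frac2d\log|\Res\tilde f|_v.
\end{align*}
Since $\sum_v\mathcal G_v(\tilde x)=\hat h_f(x)$, the product formula gives
\begin{equation}\label{eq:global}
\sum_vg_v(x,y)=\hat h_f(x)+\hat h_f(y)\quad(x\neq y),\qquad\sum_v\chi_v=\hcrit(f).
\end{equation}
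Summing Proposition~\ref{prop:mult} over all places gives
\begin{equation}\label{eq:multheight}
\Bigl|\sum_{x\in\Fix(f^n)}h(\lambda_n(x))-n(d^n+1)\hcrit(f)\Bigr|\leq9d^2n^3\Lambda.
\end{equation}

The functions $Z_i/\Res^N$ are conjugacy invariants. Evaluate them on the normalized lift attached to a point $\xi$, and use \eqref{eq:bounds}. Taking the infimum over $\xi$, we get $\log|(Z_i/\Res^N)(f)|_v\leq Nd^2\ell_v$. Hence
\begin{equation}\label{eq:hM}
\hM(f)\leq\frac d2\,\Lambda.
\end{equation}
So the next theorem implies Theorem~\ref{thm:height}(1).

\begin{theorem}\label{thm:ff}
If $f$ is not a flexible Latt\`es map, then $\hcrit(f)\geq d^{-465}\Lambda$.
\end{theorem}
\begin{proof}
Suppose that $\hcrit(f)<d^{-465}\Lambda$. In particular $\Lambda>0$. We may assume that the critical points, the set $X$, and $\Fix(f^n)$ for $n\in\sN$ are defined pointwise over $\C(B)$. By \eqref{eq:global},
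\[
\sum_v\chi_v\leq d^{-32}\Lambda.
\]
Every $x\in X$ has $\hat h_f(x)\leq d^4\hcrit(f)\leq\Lambda$. So \eqref{eq:global} also gives
\[
\sum_v\Sep_v\leq6d^{16}\Lambda\leq d^{19}\Lambda.
\]
For $n\in\sN$ we have $n\leq d^9$ and $d^n+1\leq d^{485}$. By \eqref{eq:multheight},
\[
\sum_{x\in\Fix(f^n)}h(\lambda_n(x))\leq10d^{29}\Lambda\leq d^{33}\Lambda.
\]
If $\lambda\in\C(B)$ differs from the constant $q$, then $\sum_v\log^+(1/|\lambda-q|_v)=h(\lambda)$. Therefore
\[
\sum_v\App_v\leq3d^7d^{33}\Lambda\leq d^{42}\Lambda.
\]

The numbers $\chi_v$, $\Sep_v$ and $\App_v$ are nonnegative. So, for each of the three inequalities in Theorem~\ref{thm:local}, the sum of $\ell_v$ over the places where it fails is at most $\Lambda/d^2\leq\Lambda/4$. Hence all three hold at some place with $\ell_v>0$. By Theorem~\ref{thm:local}, $f$ is a flexible Latt\`es map.
\end{proof}

\subsection{Proof of the main theorem}
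\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n\geq500$, and suppose that a fiber of $L_n$ contains infinitely many points outside $\FL_d$. Let $r_0,\ldots,r_{d^n}$ be the lengths that define this fiber. As in \cite{JX23}, we treat a map and its complex conjugate as independent variables.

Let $Y\subseteq\Rat_d\times\A^{d^n+1}$ be the algebraic set of pairs $(f,\lambda)$ such that $\lambda=(\lambda^{(i)})_i$ is an ordering of the multipliers on $\Fix(f^n)$. It is defined over $\Q$. Let $W\subseteq Y_\C\times Y_\C$ be the closed set of points $(f,\lambda,f_*,\lambda_*)$ such that
\[
\lambda^{(i)}\lambda_*^{(i)}=r_i^2\quad\text{if }r_i\neq0,\qquad\lambda^{(i)}=0\quad\text{if }r_i=0.
\]
Every map $f$ in the fiber gives a point $(f,\lambda,\bar f,\bar\lambda)$ of $W$. So the first factor defines a morphism $W\to\sM_d$ that takes infinitely many values outside $\FL_d$. Hence $W$ contains an irreducible curve whose image in $\sM_d$ is not a point and is not contained in $\FL_d$.

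Over the function field of this curve we obtain two maps $f$ and $f_*$ whose multipliers satisfy the equations above. The map $f$ is neither isotrivial nor a flexible Latt\`es map. Let $\ell_v$ and $\Lambda$ refer to $f$. By \eqref{eq:hM}, $\Lambda>0$.

Fix a place $v$. If $|\lambda^{(i)}|_v>1$, then $r_i$ is a nonzero constant, so $|\lambda_*^{(i)}|_v<1$. By \eqref{eq:attr} applied to $f_*$, this happens for at most $(2d-2)n$ indices. For each of them, $\log|\lambda^{(i)}|_v\leq n\ell_v$ by Proposition~\ref{prop:mult}. Summing over $v$ gives
\[
\sum_ih(\lambda^{(i)})\leq2dn^2\Lambda.
\]
By Theorem~\ref{thm:ff} and \eqref{eq:multheight},
\[
nd^{n-465}\Lambda\leq n(d^n+1)\hcrit(f)\leq(2dn^2+9d^2n^3)\Lambda\leq10d^2n^3\Lambda.
\]
Thus $2^{n-467}\leq10n^2$, which is false for $n\geq500$. So $L_n$ has finite fibers outside $\FL_d$.

Every complex fiber of $S_n$ lies in a fiber of $L_n$. Hence $S_n$ is quasi-finite on $\sM_d\setminus\FL_d$.
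\end{proof}

\section{Applications and open questions}\label{sec:app}
\subsection{Applications}
The same estimates show that a definite proportion of the multipliers varies in any family.

\begin{corollary}
Let $f$ be an algebraic family of rational maps of degree $d$ over an irreducible complex curve, which is neither isotrivial nor a flexible Latt\`es family. For $n\geq500$, at least $d^{n-466}$ of the $d^n+1$ multipliers on $\Fix(f^n)$ are nonconstant algebraic functions.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:ff} and \eqref{eq:multheight}, the heights of these multipliers add up to at least $(nd^{n-465}-9d^2n^3)\Lambda\geq nd^{n-466}\Lambda$. Each has height at most $n\Lambda$ by Proposition~\ref{prop:mult}, and $\Lambda>0$.
\end{proof}

To pass to number fields we use two results. First, a divisor class on a smooth complex projective variety is pseudo-effective if it has nonnegative degree on the general member of every covering family of curves \cite[Theorem~0.2]{BDPP13}. Second, let $h(f)$ be the height of $f$ in $\PP^{2d+1}$. There is a constant $C$, depending only on $d$, such that
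\[
|\hat h_f(x)-h(x)|\leq C(h(f)+1)
\]
over $\overline\Q$, and $|\hat h_f(x)-h(x)|\leq Ch(f)$ over function fields. This is the standard telescoping estimate; see \cite[\S~3]{CS93}.

\begin{proof}[Proof of Theorem~\ref{thm:height}\textup{(2)}]
Put $\epsilon=d^{-466}$. Let $Z\subseteq\sM_{d,\overline\Q}$ be an irreducible closed subset of positive dimension, not contained in $\FL_d$. By Noetherian induction, it suffices to prove the inequality on a dense open subset of each such $Z$.

Choose an irreducible variety $V$ carrying a family of maps with marked critical points $c_1,\ldots,c_{2d-2}$, such that $V\to Z$ is dominant and generically finite. Let $\overline V$ be a smooth projective birational model on which the maps to $\overline{\sM}_d$ and $\PP^{2d+1}$ are morphisms. Let $M$ and $A$ be the $\Q$-divisor classes on $\overline V$ that define $\hM(f)$ and $h(f)$. The class $M$ is big. So we can fix $j$ such that $\epsilon M-2Cd^{-j}A$ is big.

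After blowing up $\overline V$, which preserves bigness, each $f^j(c_i)$ is a morphism to $\PP^1$. Put
\[
D=d^{-j}\sum_i\bigl(f^j(c_i)\bigr)^*\mathcal O(1).
\]
Let $\Gamma\subseteq\overline V_\C$ be an irreducible curve that meets the dense open set where the family is defined and lies outside $\FL_d$. Apply Theorem~\ref{thm:height}(1) to the map $f_\Gamma$ over $\C(\Gamma)$. It gives
\[
(D+Cd^{-j}A)\cdot\Gamma\geq\hcrit(f_\Gamma)\geq2\epsilon\,M\cdot\Gamma.
\]
So $D+Cd^{-j}A-2\epsilon M$ is pseudo-effective. Adding the big class above, we find that $D-Cd^{-j}A-\epsilon M$ is big. A multiple of it is effective, so its height is bounded below on a dense open subset of $\overline V$. On the $\overline\Q$-points of such a subset,
\[
\hcrit\geq h_D-Cd^{-j}h_A-O(1)\geq\epsilon\,\hM-O(1).
\]
The image of this subset contains a dense open subset of $Z$.
\end{proof}

\subsection{Open questions}
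\subsubsection*{The least period}
For $d\geq3$, the morphism $S_1$ is not quasi-finite, by the fixed-point index formula and a dimension count. The results of \cite{Hug24,Zha26} suggest that the best period is much smaller than $500$.

\begin{question}
What is the least $n$ such that $(S_1,\ldots,S_n)$ is quasi-finite on $\sM_d\setminus\FL_d$ for every $d$?
\end{question}

\subsubsection*{Stabilization of the spectrum}
Let $m_d$ be the least integer such that $S_1,\ldots,S_{m_d}$ determine all $S_n$ on $\sM_d(\C)$. Xie \cite{Xie25} asks for bounds on $m_d$. Theorem~\ref{thm:main} shows that, outside $\FL_d$, periods beyond $500$ can only separate points in finite fibers. It does not bound $m_d$, because our argument needs a curve along which to degenerate.

\begin{question}
Is $m_d$ bounded independently of $d$?
\end{question}

\begin{thebibliography}{BDPP13}

\bibitem[BR10]{BR10} M.~Baker and R.~Rumely, \emph{Potential theory and dynamics on the Berkovich projective line}, Math. Surveys Monogr. 159, Amer. Math. Soc., 2010.

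\bibitem[BIJL14]{BIJL14} R.~Benedetto, P.~Ingram, R.~Jones and A.~Levy, \emph{Attracting cycles in $p$-adic dynamics and height bounds for postcritically finite maps}, Duke Math. J. 163 (2014).

\bibitem[BDPP13]{BDPP13} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[CS93]{CS93} G.~Call and J.~Silverman, \emph{Canonical heights on varieties with morphisms}, Compositio Math. 89 (1993).

\bibitem[DeM03]{DeM03} L.~DeMarco, \emph{Dynamics of rational maps: Lyapunov exponents, bifurcations, and capacity}, Math. Ann. 326 (2003).

\bibitem[DS89]{DS89} D.~Donoho and P.~Stark, \emph{Uncertainty principles and signal recovery}, SIAM J. Appl. Math. 49 (1989).

\bibitem[DH93]{DH93} A.~Douady and J.~Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993).

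\bibitem[EvS11]{EvS11} A.~Eremenko and S.~van Strien, \emph{Rational maps with real multipliers}, Trans. Amer. Math. Soc. 363 (2011).

\bibitem[Fav25]{Fav25} C.~Favre, \emph{Blow-up of multipliers in meromorphic families of rational maps}, arXiv:2504.20284.

\bibitem[FRL25]{FRL25} C.~Favre and J.~Rivera-Letelier, \emph{Rigidit\'e, expansion et entropie en dynamique non-archim\'edienne}, arXiv:2504.20280.

\bibitem[GOV20]{GOV20} T.~Gauthier, Y.~Okuyama and G.~Vigny, \emph{Approximation of non-archimedean Lyapunov exponents and applications over global fields}, Trans. Amer. Math. Soc. 373 (2020). Theorem labels refer to arXiv:1803.06859.

\bibitem[Gor15]{Gor15} I.~Gorbovickis, \emph{Algebraic independence of multipliers of periodic orbits in the space of rational maps of the Riemann sphere}, Mosc. Math. J. 15 (2015).

\bibitem[GL21]{GL21} S.~Gou\"ezel and T.~Lefeuvre, \emph{Classical and microlocal analysis of the X-ray transform on Anosov manifolds}, Anal. PDE 14 (2021).

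\bibitem[Hug24]{Hug24} V.~Huguin, \emph{Moduli spaces of polynomial maps and multipliers at small cycles}, arXiv:2412.19335.

\bibitem[Ing18]{Ing18} P.~Ingram, \emph{The critical height is a moduli height}, Duke Math. J. 167 (2018).

\bibitem[JX23]{JX23} Z.~Ji and J.~Xie, \emph{Homoclinic orbits, multiplier spectrum and rigidity theorems in complex dynamics}, Forum Math. Pi 11 (2023).

\bibitem[JX25]{JX25} Z.~Ji and J.~Xie, \emph{The multiplier spectrum morphism is generically injective}, arXiv:2309.15382.

\bibitem[Jon15]{Jon15} M.~Jonsson, \emph{Dynamics on Berkovich spaces in low dimensions}, in: Berkovich spaces and applications, Lecture Notes in Math. 2119, Springer, 2015.

\bibitem[Liv72]{Liv72} A.~N.~Liv\v{s}ic, \emph{Cohomology of dynamical systems}, Math. USSR Izv. 6 (1972).

\bibitem[Luo22]{Luo22} Y.~Luo, \emph{Trees, length spectra for rational maps via barycentric extensions, and Berkovich spaces}, Duke Math. J. 171 (2022).

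\bibitem[McM87]{McM87} C.~McMullen, \emph{Families of rational maps and iterative root-finding algorithms}, Ann. of Math. 125 (1987).

\bibitem[Mil93]{Mil93} J.~Milnor, \emph{Geometry and dynamics of quadratic rational maps}, Experiment. Math. 2 (1993).

\bibitem[Mil06]{Mil06} J.~Milnor, \emph{On Latt\`es maps}, in: Dynamics on the Riemann sphere, Eur. Math. Soc., 2006.

\bibitem[Sil98]{Sil98} J.~Silverman, \emph{The space of rational maps on $\PP^1$}, Duke Math. J. 94 (1998).

\bibitem[Sil12]{Sil12} J.~Silverman, \emph{Moduli spaces and arithmetic dynamics}, CRM Monogr. Ser. 30, Amer. Math. Soc., 2012.

\bibitem[Xie25]{Xie25} J.~Xie, \emph{Rigidity in complex dynamics: multiplier spectrum and dynamical Andr\'e--Oort conjecture}, arXiv:2511.12111.

\bibitem[Zdu90]{Zdu90} A.~Zdunik, \emph{Parabolic orbifolds and the dimension of the maximal measure for rational maps}, Invent. Math. 99 (1990).

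\bibitem[Zha26]{Zha26} G.-R.~Zhang, \emph{Generic reconstruction of rational maps from multipliers of periods one and two}, arXiv:2609.07383.

\end{thebibliography}

\end{document}
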